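\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{Cor}{Corollary}
\def\poly{\operatorname{poly}}
\def\polylog{\operatorname{polylog}}
\def\E{\mathbb E}

\title{Almost-Linear Time Approximation Schemes for\\ Sparse Cuts in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klein, Plotkin, and Rao showed that the sparsest cut of a $K_h$-minor-free graph can be approximated within a factor that depends only on $h$, and work of Conroy and Filtser brings this factor down to $O(\log h)$. These algorithms solve an all-pairs multicommodity flow problem. Abboud, Cohen-Addad, and Klein obtained a constant factor in near-linear time, but only for planar graphs. We show that ratio $1+\epsilon$ and almost-linear time can be achieved together on all minor-free graphs. Our algorithm is randomized, allows polynomially bounded edge capacities and vertex weights, and runs in $2^{\poly(h/\epsilon)}n^{1+o(1)}$ time. Within the same time, it finds a family of cuts that matches every cut of the graph up to a factor $1+\epsilon$ in capacity and up to an $\epsilon$ fraction of the total weight. This gives a bicriteria approximation scheme for minimum bisection, where the scheme of Fox, Klein, and Mozes needs $n^{\poly(1/\epsilon)}$ time and a planar input. For fixed $h$ and $\epsilon$, the running time is that of polylogarithmically many minimum-cost flow computations. We use neither embeddings nor the graph minor structure theorem.
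\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be an undirected graph with edge capacities $c$ and vertex weights $w$, and put $W=w(V)$. For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one end in $S$. If $0<w(S)<W$, the \emph{quotient} and the \emph{sparsity} of $S$ are
\[
 \frac{c(\partial S)}{\min\{w(S),W-w(S)\}}\qquad\text{and}\qquad\frac{c(\partial S)}{w(S)\,(W-w(S))}.
\]
Minimizing them is the \emph{minimum quotient cut} problem and the (uniform) \emph{sparsest cut} problem, respectively. In \emph{minimum bisection}, we minimize $c(\partial S)$ subject to $w(S)=W/2$. We call $G$ \emph{$K_h$-minor-free} if it does not have $h$ disjoint connected subgraphs with an edge between every two of them.

For sparsest cut in general graphs, Leighton and Rao~\cite{LR} obtained ratio $O(\log n)$ and Arora, Rao, and Vazirani~\cite{ARV} obtained $O(\sqrt{\log n})$. Klein, Plotkin, and Rao~\cite{KPR} proved that the linear program of~\cite{LR} has gap $\poly(h)$ on $K_h$-minor-free graphs. The decompositions of Conroy and Filtser~\cite{CF} improve this to $O(\log h)$, and expanders show that this linear program can do no better.

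Faster algorithms replace the linear program by a few single-commodity flows. Khandekar, Rao, and Vazirani~\cite{KRV} introduced this approach, and Sherman~\cite{Sherman} refined it. The resulting ratios grow with $n$.

\subsection{Planar graphs and small-set expanders}
More is known in the plane, where a minimal cut is a cycle of the dual graph. Park and Phillips~\cite{PP} solved minimum quotient cut exactly in $\tilde O(n^2W)$ time and Rao~\cite{Rao} gave a $3.5$-approximation in $\tilde O(n^2)$ time.\footnote{The $\tilde O$-notation hides logarithmic factors.} Abboud, Cohen-Addad, and Klein~\cite{ACK} improved the exact bound to $\tilde O(n^{3/2}W)$ and gave the first constant-factor approximation in near-linear time. Patel~\cite{Patel} extended exact polynomial-time computation to graphs of fixed genus. Fox, Klein, and Mozes~\cite{FKM} found, in $n^{\poly(1/\epsilon)}$ time, a nearly balanced cut of a planar graph whose capacity is within a factor $1+\epsilon$ of a minimum bisection. All of these algorithms rely on an embedding.

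Arora, Ge, and Sinop~\cite{AGS}, building on Guruswami and Sinop~\cite{GS}, gave a $(1+\epsilon)$-approximation for sparsest cut in $2^{O(r)}\poly(n)$ time, provided that sets of size at most $n/r$ expand much more than the optimum does. Like ours, their approach amounts to deciding the side of a few vertices. Their hypothesis can fail even on trees.

This leaves two questions for minor-free graphs. Is a constant ratio possible in close to linear time, as it is in the plane? If so, can the ratio be taken arbitrarily close to $1$? We answer both affirmatively. We know of no published almost-linear time approximation scheme even for planar graphs.

\subsection{Our approximation schemes}
We compute a $(1+\epsilon)$-approximate sparsest cut or minimum quotient cut in $2^{\poly(h/\epsilon)}n^{1+o(1)}$ time (Theorem~\ref{Thm:Sparsest}). The factor $n^{o(1)}$ comes only from the minimum-cost flow algorithm of Chen et al.~\cite{CKLPPS}. A recent preprint~\cite{NearLinearFlow} announces a near-linear time flow algorithm, which would turn this factor into $\polylog n$. We do not rely on it.

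Let us outline the algorithm. Fix an unknown optimal cut $S$. We maintain a few \emph{terminals} whose sides have been guessed, and we solve a convex relaxation whose level sets form a chain of cheap cuts. The only obstacle to finding a good cut in this chain is a level of large weight. Such a level can either be split cheaply, or we can route a substantial flow from its weight to a few new terminals. Guessing their sides then raises the value of the relaxation, and this can happen only $\poly(1/\epsilon)$ times.

A few vertices may well be unable to absorb a substantial flow; think of a grid. We therefore \emph{add capacity} along some random paths. The paths are drawn from a flow of low congestion, so $S$ crosses them rarely and its capacity hardly changes. Since $G$ is minor-free, two such paths meet with probability $1/\poly(h)$. We use this to show that $\poly(h\log n)$ paths intercept a constant fraction of the flow, which the added capacity then carries to $\poly(h\log n/\epsilon)$ terminals. These are too many to guess. However, the logarithm is that of the number of sources, so two more applications of the same step reduce $\log n$ to $\log\log\log n$.

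Three ingredients come from earlier work. The connection between total variation minimization and chains of minimum cuts appears in Hochbaum~\cite{Hochbaum} and Chambolle~\cite{Chambolle}. The random paths are produced by the cut-matching game of~\cite{KRV}, which Louis~\cite{Louis} adapted to directed graphs. That random paths in a minor-free graph must meet goes back to Biswal, Lee, and Rao~\cite{BLR}, and we use the argument of Korhonen and Lokshtanov~\cite{KL}. We include proofs of the forms that we need.

\subsection{Applications}
The algorithm does not need to know $w(S)$. It therefore approximates the minimum capacity of a cut of each weight, for all weights at once. In particular, we get a bicriteria scheme for minimum bisection and balanced cut. This extends the result of~\cite{FKM} from planar to minor-free graphs and reduces the exponent of $n$ from $\poly(1/\epsilon)$ to $1+o(1)$. We also get approximation schemes for edge expansion, conductance, and normalized cut. For graphs of bounded genus, none of the algorithms needs an embedding.

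\section{Definitions and Notation}\label{sec:Prelim}
Throughout, the input $G$ is a simple connected $K_h$-minor-free graph with $n$ vertices, so it has $O(nh\sqrt{\log h})$ edges~\cite{Kostochka,Thomason}. Input capacities are positive integers, weights are non-negative integers, both are bounded by $\poly(n)$, and $W>0$. We assume that $0<\epsilon\le1$ and, by increasing $h$ if necessary, that $h\ge4$ is a power of two. For a function $a$ on vertices or edges, $a(S)$ denotes its sum over a set $S$. In a directed graph, $\partial^+U$ is the set of arcs leaving $U$.

A \emph{supply} is a function $s:V\to\mathbb R_{\ge0}$. A \emph{flow from $s$ to $Y\subseteq V$} is a collection of weighted paths that end in $Y$, such that the paths starting at $v$ have total weight at most $s(v)$. A path may be a single vertex. The \emph{value} of the flow is its total weight. It is \emph{feasible} for $c$ if the paths through each edge $e$ have total weight at most $c(e)$. If $\nu(v)$ is the weight of the paths ending at $v$, then a feasible flow satisfies
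\begin{equation}\label{eq:Flow}
 s(U)\ \ge\ \nu(U)-c(\partial U)\qquad\text{for all }U\subseteq V.
\end{equation}

A \emph{flow computation} finds a minimum-cost circulation and optimal dual potentials in a directed graph with $\poly(h/\epsilon)\,n$ arcs whose capacities and costs have $O(\log(nh/\epsilon))$ bits. This takes $\poly(h/\epsilon)\,n^{1+o(1)}$ time~\cite{CKLPPS,Deterministic}; the potentials are distances in the residual graph and can be found with~\cite{BNW}. An acyclic maximum flow is a special case. We assume unit-cost real arithmetic for the random projections and random walks of Section~\ref{sec:Paths}.

\section{A Convex Relaxation}\label{sec:Relax}
In this section, $G$ need not be minor-free. Fix powers of two $\Lambda>0$ and $\delta\le1/32$. A \emph{state} consists of capacities $c$, disjoint sets $X_0,X_1\subseteq V$ of \emph{terminals}, and a number $\zeta\in(0,1]$. A set $S$ is \emph{consistent} with the state if $X_1\subseteq S\subseteq V\setminus X_0$.

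Let $q$ be the convex piecewise linear function that interpolates $\Lambda(t^2-t)$ at the multiples of $\delta$ in $[0,1]$, has slope $-\Lambda$ for $t<0$, and has slope $\Lambda$ for $t>1$. Put
\[
 p(t)=\Lambda(1-2t),\qquad \psi(z)=|z|+\delta\max\{|z|-\zeta,0\}.
\]
For $t\in[0,1]$, every subgradient of $q$ at $t$ is within $\delta\Lambda$ of $-p(t)$. The \emph{value} of the state is
\[
 \Phi=\min\Bigl\{\sum_{uv\in E}c(uv)\,\psi(x_u-x_v)+\sum_{v\in V}w(v)\,q(x_v)\ :\ x=0\text{ on }X_0,\ x=1\text{ on }X_1\Bigr\}.
\]
Since $q\ge-\Lambda/4$ and $q(0)=q(1)=0$, every consistent set $S$ gives
\begin{equation}\label{eq:Range}
 -\Lambda W/4\ \le\ \Phi\ \le\ (1+\delta)\,c(\partial S).
\end{equation}
We think of $\zeta$ as tiny. The second term of $\psi$ then gives each edge the capacity $(1+\delta)c(uv)$, of which $\delta c(uv)$ stays unused whenever $x_u=x_v$. This can be read from the optimality conditions, which we derive in Appendix~\ref{sec:ProofDual}.

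\begin{Lem}\label{Lem:Dual}
One flow computation finds a minimizer $x\in[0,1]^V$. For this $x$, there are numbers $f(u,v)=-f(v,u)$ for $uv\in E$, and $p_v$ for non-terminals $v$, such that
\begin{enumerate}
\item $f(u,v)/c(uv)$ is a subgradient of $\psi$ at $x_u-x_v$, and
\item $\sum_uf(v,u)=w(v)p_v$, and $-p_v$ is a subgradient of $q$ at $x_v$.
\end{enumerate}
In particular, $|f(u,v)|\le(1+\delta)c(uv)$ for all edges, $f(u,v)\ge c(uv)$ if $x_u>x_v$, and $|f(u,v)|\le c(uv)$ if $x_u=x_v$.
\end{Lem}

We write $\{x>t\}$ for $\{v:x_v>t\}$, and so on, and call $\{x=t\}$ the \emph{level} $t$. Let $\partial_tT$ be the set of edges of $\partial T$ with both ends in level $t$. The next lemma compares the threshold sets of $x$ with an arbitrary consistent set.

\begin{Lem}\label{Lem:Round}
Let $S$ and $T$ be consistent and suppose that $\{x>t\}\subseteq T\subseteq\{x\ge t\}$. Then
\[
 c(\partial T)\ \le\ (1+\delta)\,c(\partial S)+p(t)\bigl(w(T)-w(S)\bigr)+\delta\Lambda\,w(T\triangle S)+2c(\partial_tT).
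\]
\end{Lem}
\begin{proof}
Let $F(U)$ be the sum of $f(u,v)$ over edges with $u\in U$ and $v\notin U$. By Lemma~\ref{Lem:Dual}, $F(S)\le(1+\delta)c(\partial S)$ and $F(T)\ge c(\partial T)-2c(\partial_tT)$. There is no terminal in $T\triangle S$, so
\[
 F(T)-F(S)=\sum_{v\in T\setminus S}w(v)p_v-\sum_{v\in S\setminus T}w(v)p_v.
\]
As $p$ is decreasing, we have $p_v\le p(t)+\delta\Lambda$ in the first sum and $p_v\ge p(t)-\delta\Lambda$ in the second.
\end{proof}

The unused capacity inside a level turns a flow to new terminals into an increase of $\Phi$.

\begin{Lem}\label{Lem:Progress}
Let $Z$ be a subset of a level $t\in[1/4,3/4]$, let $c'\ge c$, and let $0<\theta\le\Lambda/16$. Suppose that $G[Z]$ has a flow of value $\varphi$ from $\theta w$ to a set $Y\subseteq Z$ that is feasible for $c'$. Form a new state with capacities $c'$ and any $\zeta'\le\zeta$ by adding each vertex of $Y$ to $X_0$ or to $X_1$. Its value $\Phi'$ satisfies
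\[
 \Phi'\ \ge\ \Phi+\delta\varphi/8-\delta\zeta\,c(E).
\]
\end{Lem}
\begin{proof}
Decreasing $\zeta$ can only increase the value, so assume that $\zeta'=\zeta$. Let $y\in[0,1]^V$ be a minimizer for the new state. For every edge,
\[
 c'(uv)\,\psi(y_u-y_v)\ \ge\ c(uv)\,\psi(x_u-x_v)+f(u,v)\bigl((y_u-y_v)-(x_u-x_v)\bigr).
\]
For an edge of $G[Z]$ we have $x_u=x_v$ and $|f(u,v)|\le c(uv)$. With $z=y_u-y_v$, we use instead
\[
 c'(uv)\,\psi(z)\ \ge\ c'(uv)|z|+\delta c(uv)(|z|-\zeta)\ \ge\ f(u,v)z+\delta c'(uv)|z|-\delta\zeta c(uv).
\]
For a vertex $v$ that is not an old terminal, put $D_v=q(y_v)-q(x_v)+p_v(y_v-x_v)\ge0$. Since $y=x$ on the old terminals, summing over all edges and applying Lemma~\ref{Lem:Dual} gives
\begin{equation}\label{eq:Progress}
 \Phi'-\Phi\ \ge\ \sum_{v\in Z}w(v)D_v+\delta\sum_{uv\in E(G[Z])}c'(uv)\,|y_u-y_v|-\delta\zeta\,c(E).
\end{equation}
Let $s(v)\le\theta w(v)$ be the weight of the flow paths starting at $v$. Each path ends at a vertex where $y$ is $0$ or $1$. Hence the second sum in~\eqref{eq:Progress} is at least $\sum_{v\in Z}s(v)\min\{y_v,1-y_v\}$.

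It remains to see that each $v\in Z$ contributes at least $\delta s(v)/8$. This is clear if $\min\{y_v,1-y_v\}\ge1/8$. Otherwise $|y_v-x_v|\ge1/8$, and
\[
 D_v\ \ge\ \int_0^{1/8}(2\Lambda z-2\delta\Lambda)\,dz\ \ge\ \Lambda/128.
\]
Then $w(v)D_v\ge s(v)\Lambda/(128\theta)\ge s(v)/8$.
\end{proof}

\section{Cuts in Minor-free Graphs}\label{sec:Main}
We now give the algorithm. Minor-freeness enters only through the following lemma, whose proof occupies Sections~\ref{sec:Paths} and~\ref{sec:Gather}. Put $b=2^{-13}$ and $L=\log_2\log_2\log_2(n+16)$.

\begin{Lem}\label{Lem:Gather}
Let $H$ be a $K_h$-minor-free graph with at most $n$ vertices and capacities $c$. Let $s$ be a supply with total $\sigma>0$, and let $\rho\le1$ be a power of two. There is a randomized algorithm that uses $\poly(h\log n/\rho)$ flow computations, reports failure with probability at most $\rho$, and otherwise returns either
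\begin{enumerate}
\item a set $U$ with $c(\partial U)\le\sigma$ and $s(U),\,s(V(H)\setminus U)\ge b\sigma$, or
\item capacities $c'\ge c$ and a set $Y$ of $\poly(hL/\rho)$ vertices, such that some flow of value $b\sigma$ from $s$ to $Y$ is feasible for $c'$.
\end{enumerate}
If we define $c'=c$ whenever the second outcome does not occur, then $\E[c'(e)]\le(1+\rho)c(e)$ for every edge $e$.
\end{Lem}

\paragraph{The search:}
Given $\Lambda$ and $\delta$, put
\[
 \theta=b\delta^2\Lambda,\qquad D=\frac{32}{b^2\delta^4},\qquad\rho=\frac{b\delta^2}{64D}.
\]
We explore a tree of states. The root has the input capacities, which we denote by $c_0$ from now on, and no terminals. In every state, $\zeta$ is the largest power of two, at most $1$, with $\zeta\,c(E)\le b^2\delta^3\Lambda W/32$. States at depth $D$ are discarded. Any other state is processed as follows.

Compute $x$ with Lemma~\ref{Lem:Dual}. Each non-empty level $t\in[1/4,3/4]$ starts out as one \emph{piece}. While some piece $Z$ has $w(Z)>\delta W$, apply Lemma~\ref{Lem:Gather} to $G[Z]$ with the supply $\theta w$.
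\begin{itemize}
\item If it fails, discard the state.
\item If it returns $U$, replace $Z$ by the two pieces $U$ and $Z\setminus U$.
\item If it returns $c'$ and $Y$, stop processing the state and create $3^{|Y|}$ children. They have capacities $c'$ on $G[Z]$ and $c$ elsewhere. There is one child for each way of adding each vertex of $Y$ to $X_0$, to $X_1$, or to neither.
\end{itemize}
If all pieces end up with weight at most $\delta W$, we call the state \emph{finished}. It outputs an ordering of $V$ by non-increasing $x$ in which each piece is contiguous.

A piece created by a split has weight at least $b\delta W$. So a state calls Lemma~\ref{Lem:Gather} at most $1/(b\delta)$ times, and its splits cut edges of total capacity at most $\theta W/(b\delta)=\delta\Lambda W$. For some constant $C$, the number of states is at most
\[
 2^{\poly(h/\delta)\,L^C}\ \le\ 2^{\poly(h/\delta)}\cdot2^{L^{2C}}\ =\ 2^{\poly(h/\delta)}\cdot O(\log n).
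\]
The search thus uses $2^{\poly(h/\delta)}\polylog n$ flow computations.

For $\tau\in[0,W]$, a \emph{level of $\tau$} is a value $t$ taken by $x$ with $w(\{x>t\})\le\tau\le w(\{x\ge t\})$. If the state is finished and $t\in[1/4,3/4]$, then adding pieces of level $t$ one at a time gives a prefix $T$ of the ordering with
\begin{equation}\label{eq:Prefix}
 \{x>t\}\subseteq T\subseteq\{x\ge t\},\qquad\tau\le w(T)\le\tau+\delta W,\qquad c(\partial_tT)\le\delta\Lambda W.
\end{equation}
This prefix is consistent because $0<t<1$.

\begin{Lem}\label{Lem:Branch}
Fix $S\subseteq V$ with $c_0(\partial S)\le\Lambda W/4$. With probability at least $1/2$, $S$ is consistent with some finished state in which $c(\partial S)\le(1+\delta)c_0(\partial S)$. If also $w(S)\le b^2\delta^3W/4$ and $c_0(\partial S)\le\Lambda w(S)/4$, then the same holds with the further requirement that $X_1=\emptyset$.
\end{Lem}
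\begin{proof}
We follow one branch from the root. For the first claim, we always take the child that adds $Y\cap S$ to $X_1$ and $Y\setminus S$ to $X_0$. For the second claim, we add $Y\setminus S$ to $X_0$ and leave out $Y\cap S$. In both cases $S$ stays consistent.

The branch makes at most $D/(b\delta)$ calls to Lemma~\ref{Lem:Gather}. So some call fails with probability at most $\delta/64$, and the expected value of $c(\partial S)$ in the last state is at most
\[
 (1+\rho)^{D/(b\delta)}c_0(\partial S)\ \le\ (1+\delta/32)\,c_0(\partial S).
\]
Capacities never decrease. By Markov's inequality, with probability at least $1/2$ no call fails and $c(\partial S)\le(1+\delta)c_0(\partial S)$ along the whole branch. Assume this from now on.

In each step, the flow of Lemma~\ref{Lem:Gather} has value at least $b\theta\delta W=b^2\delta^3\Lambda W$. At least half of it ends at vertices that become terminals. This is trivial for the first claim. For the second, \eqref{eq:Flow} bounds the flow ending in $S$ by
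\[
 \theta w(S)+(1+\delta)c_0(\partial S)\ \le\ 2\Lambda w(S)\ \le\ b^2\delta^3\Lambda W/2.
\]
By Lemma~\ref{Lem:Progress} and the choice of $\zeta$, each step increases $\Phi$ by at least $b^2\delta^4\Lambda W/32=\Lambda W/D$. By~\eqref{eq:Range}, the total increase is less than $\Lambda W$. So the branch does not reach depth $D$, and its last state is finished.
\end{proof}

Our first theorem approximates all cuts, with an additive error in the weight.

\begin{theorem}\label{Thm:Profile}
Given a $K_h$-minor-free graph $G$ with capacities $c_0$ and weights $w$, one can compute $2^{\poly(h/\epsilon)}\polylog n$ orderings of $V$ in $2^{\poly(h/\epsilon)}n^{1+o(1)}$ time, such that the following holds with high probability. For every $S\subseteq V$, some prefix $T$ of some ordering satisfies
\[
 |w(T)-w(S)|\le\epsilon W\qquad\text{and}\qquad c_0(\partial T)\le(1+\epsilon)\,c_0(\partial S).
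\]
\end{theorem}
\begin{proof}
Let $\delta$ be the largest power of two that is at most $\epsilon^2/100$. Run the search $O(\log n)$ times for each power of two $\Lambda$ between $1/W$ and $8c_0(E)/\epsilon$. It suffices to consider one cheapest set $S$ of each weight. There are only $\poly(n)$ weights, so by a union bound we may fix $S$. Put $\tau=w(S)$ and $\kappa=c_0(\partial S)$. The sets $\emptyset$ and $V$ are prefixes, so assume that $\kappa\ge1$.

Consider a $\Lambda$ with $4\kappa\le\epsilon\Lambda W\le8\kappa$. With high probability, some run has a finished state as in Lemma~\ref{Lem:Branch}. Let $t$ be a level of $\tau$ in this state, and note that
\[
 (1+\delta)^2\kappa+4\delta\Lambda W\ \le\ (1+3\delta+32\delta/\epsilon)\kappa\ \le\ (1+\epsilon)\kappa.
\]
If $t\in[1/4,3/4]$, take $T$ from~\eqref{eq:Prefix}. As $|p(t)|\le\Lambda$, Lemma~\ref{Lem:Round} gives $c(\partial T)\le(1+\epsilon)\kappa$.

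If $t<1/4$, take $T=\{x>t\}$, and if $t>3/4$, take $T=\{x\ge t\}$. In both cases $T$ is consistent, $\partial_tT=\emptyset$, and $p(t)(w(T)-\tau)\le-\frac\Lambda2|w(T)-\tau|$. Lemma~\ref{Lem:Round} gives
\[
 c(\partial T)+\tfrac\Lambda2\,|w(T)-\tau|\ \le\ (1+\epsilon)\kappa.
\]
This bounds $c(\partial T)$ and shows that $|w(T)-\tau|\le4\kappa/\Lambda\le\epsilon W$. Finally, $c_0\le c$.
\end{proof}

The additive error is too large when the sparsest cut has a very light side. The same orderings handle that case as well.

\begin{theorem}\label{Thm:Light}
There is an $\eta=\Omega(\epsilon^6)$ with the following property. Fix $S$ with $0<w(S)\le\eta W$ and put $\phi=c_0(\partial S)/w(S)$. With high probability, some prefix $T$ of an ordering from Theorem~\ref{Thm:Profile} satisfies
\[
 0<w(T)\le\epsilon W\qquad\text{and}\qquad c_0(\partial T)\le(1+\epsilon)\,\phi\,w(T).
\]
\end{theorem}
\begin{proof}
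Take $\eta=b^2\delta^3/4$ and consider a $\Lambda$ with $4\phi\le\Lambda\le8\phi$. With high probability, some run has a finished state as in the second part of Lemma~\ref{Lem:Branch}. Both $S$ and $\emptyset$ are consistent with it. Put $\lambda=(1+\epsilon/2)\phi$, define $t_0\in[1/4,1/2]$ by $p(t_0)=\lambda$, and let $T_0=\{x\ge t_0\}$. By Lemma~\ref{Lem:Round},
\[
 c(\partial T_0)\ \le\ (\lambda+\delta\Lambda)\,w(T_0)+\bigl((1+\delta)^2\phi+\delta\Lambda-\lambda\bigr)w(S)\ <\ (\lambda+\delta\Lambda)\,w(T_0).
\]
Hence $w(T_0)>0$, and we are done if $w(T_0)\le\epsilon W$.

Otherwise, let $t$ be a level of $\tau=\epsilon W/2$. Then $t\ge t_0$, so $p(t)\le\lambda$. Comparing $\{x\ge t\}$ with $\emptyset$ in Lemma~\ref{Lem:Round} gives $p(t)\ge-\delta\Lambda$, so $t\le3/4$. Take $T$ from~\eqref{eq:Prefix}. It has $\epsilon W/2\le w(T)\le\epsilon W$, and comparing it with $\emptyset$ gives
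\[
 c(\partial T)\ \le\ (\lambda+\delta\Lambda)\,w(T)+2\delta\Lambda W\ \le\ \Bigl(1+\frac\epsilon2+8\delta+\frac{32\delta}\epsilon\Bigr)\phi\,w(T)\ \le\ (1+\epsilon)\,\phi\,w(T).\qedhere
\]
\end{proof}

\section{Finding Intersecting Paths}\label{sec:Paths}
We turn to the proof of Lemma~\ref{Lem:Gather}. In this section, we find either a balanced cut or a distribution on paths that has low congestion and whose samples often meet. We allow a random path to be \emph{empty}, in which case it has no ends and meets nothing.

The following lemma is adapted from~\cite{KL}; see~\cite{KS} for a better dependence on $h$. Its proof is in Appendix~\ref{sec:ProofMeet}.

\begin{Lem}\label{Lem:Meet}
Let $\pi$ be a distribution on the vertices of a $K_h$-minor-free graph, and let $P$ be a random path with
\[
 \sum_{u,v}\min\bigl\{\pi(u)\pi(v),\ \Pr[P\text{ goes from }u\text{ to }v]\bigr\}\ \ge\ 1-\frac1{3h^2}.
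\]
Then two independent copies of $P$ share a vertex with probability at least $1/(3h^4)$.
\end{Lem}

We will need such paths in a residual graph, so the next lemma is about directed graphs.

\begin{Lem}\label{Lem:Route}
Let $R$ be a directed graph with arc capacities $r$ whose underlying graph is $K_h$-minor-free. Let $a$ be a supply with total $A>0$ that is positive on at most $k$ vertices. For a power of two $\alpha=O(h^2\log^4(kh))$, there is a randomized algorithm that uses $\poly(\alpha)$ flow computations and returns either
\begin{enumerate}
\item a set $U$ with $r(\partial^+U)\le A/2$ and $A/4\le a(U)\le3A/4$, or
\item a procedure that samples, in $\poly(\alpha)\,n$ time, a directed path $P$ with
\[
 \Pr[P\text{ starts at }v]\le\alpha\,a(v)/A\qquad\text{and}\qquad\Pr[P\text{ uses }e]\le\alpha\,r(e)/A
\]
for all vertices $v$ and arcs $e$.
\end{enumerate}
With probability at least $1/2$, it returns either a set or a procedure for which two independent samples share a vertex with probability at least $1/(3h^4)$.
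\end{Lem}

The rest of this section proves the lemma. Let $\ell$ be the least power of two above $C\log^2(kh)$, for a large constant $C$, and put
\[
 \beta=\frac1{8h^2\ell},\qquad\mu=\frac\beta2,\qquad\alpha=\frac{2\ell}\mu.
\]
We keep a set $I$ of \emph{active} vertices, initially the support of $a$. As long as $a(I)\ge A/2$, we start a \emph{run} of $\ell$ rounds. A run either completes, and then we stop, or it is aborted and $I$ shrinks.

\paragraph{A run:}
Let $\pi(v)=a(v)/a(I)$ for $v\in I$. The run builds a Markov chain $V_0,\ldots,V_\ell$ on $I$, one step per round, in which every $V_j$ has distribution $\pi$. Suppose that $V_0,\ldots,V_j$ are defined. Draw independent Gaussians $g(u)$ of mean $0$ and variance $1/\pi(u)$, and compute
\[
 y(v)=\E[g(V_0)\mid V_j=v]-\E[g(V_0)],
\]
where the expectations are over the chain. Split $a$ on $I$ as $a_1+a_2$, with equal totals, so that $a_1$ is supported where $y$ is at most its $\pi$-median and $a_2$ where $y$ is at least this median. For $(i,i')=(1,2)$ and $(2,1)$, compute an acyclic maximum flow in $R$ with supplies $\mu a_i$ and demands $\mu a_{i'}$. If either flow has value less than $\mu\,a(I)(1/2-\beta)$, abort the run.

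Otherwise, define the step from $V_j=v$ as follows. With probability $1/2$, stay at $v$. With the remaining probability, choose $i$ with probability $a_i(v)/a(v)$ and choose a uniformly random unit of the supply $\mu a_i(v)$. If this unit is routed, follow the flow: at each vertex, take an outgoing arc or stop, in proportion to the flow that leaves along that arc or is absorbed there. If the unit is not routed, \emph{jump} to a vertex chosen in proportion to the unmet demand. Given $i$, the step ends at a vertex distributed in proportion to $a_{i'}$, so $V_{j+1}$ has distribution $\pi$.

A step jumps with probability at most $\beta$. It uses an arc $e$ with probability at most $r(e)/(\mu\,a(I))\le2r(e)/(\mu A)$. Since the flows are acyclic, we can sample a step, or push a signed measure through it, in linear time. Pushing the measure $g\pi$ through the first $j$ steps gives $y$.

\paragraph{Aborted runs:}
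When a run is aborted, the max-flow min-cut theorem gives a set $U$ with
\[
 r(\partial^+U)+\mu\,a_i(V(R)\setminus U)+\mu\,a_{i'}(U)\ <\ \mu\,a(I)(1/2-\beta).
\]
So $r(\partial^+U)\le\mu A/2$, and both $U$ and its complement have $\pi$-measure more than $\beta$. We remove from $I$ the side of smaller $\pi$-measure. This decreases $a(I)$ by more than $\beta A/2$, so there are at most $1/\beta+1$ runs.

Suppose that all runs are aborted. At the end, $A/4\le a(I)<A/2$. Let $U_1$ be the union of those sets $U$ that were themselves removed, and let $U_2$ be the union of the removed complements. Both are disjoint from the final $I$, and one of them has $a$-weight at least $A/4$. We return $U_1$ or $V(R)\setminus U_2$ accordingly. The returned set is a union or an intersection of sets $U$, so each arc leaving it leaves one of them. Its outgoing capacity is therefore at most $(1/\beta+1)\mu A/2\le A/2$.

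\paragraph{A completed run:}
If a run completes, we sample $P$ by simulating its chain. If some step jumps, $P$ is empty. Otherwise the steps form a directed walk, and $P$ is a simple path from $V_0$ to $V_\ell$ within this walk. The two bounds in the second outcome follow from $\pi\le2a/A$ and from the bound for a single step.

It remains to show that samples meet. We use the following form of the analysis in~\cite{KRV}, proved in Appendix~\ref{sec:ProofMix}.

\begin{Lem}\label{Lem:Mix}
With probability at least $1-e^{-\ell/120}$, a run is either aborted or produces a chain for which $(V_0,V_\ell)$ is within total variation distance $1/(6h^2)$ of $\pi\times\pi$.
\end{Lem}

For large $C$ we have $(1/\beta+1)e^{-\ell/120}\le1/2$. So with probability at least $1/2$, this conclusion holds for every run. The chain of a completed run jumps with probability at most $\ell\beta=1/(8h^2)$. As $1/6+1/8\le1/3$, Lemma~\ref{Lem:Meet} applies to $P$. This proves Lemma~\ref{Lem:Route}.

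\section{Finding Few Terminals}\label{sec:Gather}
We first prove a version of Lemma~\ref{Lem:Gather} in which the number of terminals is polylogarithmic in the number of sources.

\begin{Lem}\label{Lem:OneLevel}
Let $H$, $c$, $s$, $\sigma$, and $\rho$ be as in Lemma~\ref{Lem:Gather}, and suppose that $s$ is positive on at most $k$ vertices. There is a randomized algorithm that uses $\poly(h\log(2k)/\rho)$ flow computations, reports failure with probability at most $\rho$, and otherwise returns either
\begin{enumerate}
\item a set $U$ with $c(\partial U)\le\sigma$ and $s(U),\,s(V(H)\setminus U)\ge\sigma/8$, or
\item capacities $c'\ge c$, a set $Y$ of $\poly(h\log(2k)/\rho)$ vertices, and the amounts $\nu(v)$ delivered to the vertices of $Y$ by a flow of value $\sigma/2$ from $s$ that is feasible for $c'$.
\end{enumerate}
With $c'=c$ outside the second outcome, $\E[c'(e)]\le(1+\rho)c(e)$ for every edge $e$.
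\end{Lem}
\begin{proof}
Take $\alpha$ from Lemma~\ref{Lem:Route} and put
\[
 N=16h^4\alpha/\rho,\qquad\gamma=\rho\sigma/(4N\alpha).
\]
We grow a vertex set $X$, initially empty. While the maximum flow from $s$ to $X$ under $c$ has value less than $\sigma/2$, we do the following iteration. We report failure if more than $N$ iterations are needed.

Let $f(u,v)$ be the net amount that a maximum flow sends from $u$ to $v$, and let $a\le s$ be its unused supply. The total of $a$ is $A>\sigma/2$. Apply Lemma~\ref{Lem:Route} to $a$ and the residual capacities $r(u,v)=c(uv)-f(u,v)$. If it returns a sampling procedure, draw one path $P$ and add its vertices to $X$. If it returns a set $U$, we return $U$. This is a valid output: each side has supply at least $A/4\ge\sigma/8$, and the net flow out of $U$ is at most $\sigma/2$, so $c(\partial U)\le r(\partial^+U)+\sigma/2\le\sigma$.

\emph{Number of iterations.}
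Suppose that $P$ has been drawn. Give each path $P'$ the weight $(A/\alpha)\Pr[P']$. By Lemma~\ref{Lem:Route}, these paths respect the unused supply and the residual capacities. Keep those that meet $P$, and stop each at its first vertex on $P$. Augmenting along them shows that the maximum flow to the new set $X$ exceeds the old one by at least $(A/\alpha)\Pr[P'\text{ meets }P]$, where the probability is over an independent sample $P'$.

Define the \emph{score} to be the maximum flow value, or $\sigma$ once a set $U$ has been returned. The score never decreases and is at most $\sigma$. Conditioned on the past, each iteration increases it in expectation by at least
\[
 \frac12\cdot\frac{\sigma}{2\alpha}\cdot\frac1{3h^4}.
\]
So the expected number of iterations is at most $12h^4\alpha$, and we fail with probability at most $\rho$.

\emph{Collecting the flow.}
When the loop ends, compute a feasible flow of value exactly $\sigma/2$ from $s$ to $X$. Walk along each of the sampled paths in turn, and at each vertex pick up the flow delivered there, unless it was picked up before. Whenever the load is at least $\gamma$, and also at the end of the path, leave the whole load at the current vertex for good and add this vertex to $Y$. Then $|Y|\le\sigma/(2\gamma)+N=\poly(h\log(2k)/\rho)$.

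The load carried over an edge of a path is always less than $\gamma$. So the resulting flow to $Y$ is feasible for the capacities $c'$ obtained by adding $\gamma$ to $c(e)$ once for each sampled path through $e$. The two residual capacities of $e$ sum to $2c(e)$. Hence, conditioned on the past, a sampled path uses $e$ with probability at most $2\alpha c(e)/A\le4\alpha c(e)/\sigma$. It follows that
\[
 \E[c'(e)-c(e)]\ \le\ N\gamma\cdot4\alpha c(e)/\sigma\ =\ \rho\,c(e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:Gather}]
We apply Lemma~\ref{Lem:OneLevel} up to three times, with $\rho/8$ in place of $\rho$. The first call gets $c_1=c$ and $s_1=s$. If call $j$ has the second outcome, let $c_{j+1}$ and $\nu_j$ be the capacities and amounts that it returns, and put $s_{j+1}=\nu_j/16$. The total of $s_j$ is $\sigma_j=\sigma/32^{j-1}$. The failure probability is at most $\rho$, and each capacity grows in expectation by a factor of at most $(1+\rho/8)^3\le1+\rho$.

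Suppose that call $j$ returns a set $U$, and let $U'$ be $U$ or its complement. We have $c(\partial U)\le c_j(\partial U)\le\sigma_j$ and $s_j(U')\ge\sigma_j/8$. For $i<j$, the flow of call $i$ is feasible for $c_j$, so~\eqref{eq:Flow} gives $s_i(U')\ge16s_{i+1}(U')-\sigma_j$. By downward induction on $i$, we get $s(U')\ge\sigma_j/8\ge b\sigma$. We return $U$.

Otherwise, we return $c'=c_4$ and the set $Y$ of the third call. The third flow has value $\sigma_3/2=\sigma/2^{11}$. Since $s_3\le\nu_2$ and $s_2\le\nu_1$, we can extend its paths backwards by parts of the second flow and then by parts of the first. The result is a flow from $s$ to $Y$ that is feasible for $3c_4$. Dividing it by $4$ gives the flow of value $b\sigma$. Each call reduces the size of the support from $k$ to $\poly(h\log(2k)/\rho)$, so $|Y|=\poly(hL/\rho)$.
\end{proof}

The numbers in our flow computations stay short. All parameters are powers of two, and every increment $\gamma$ in the search is an integer $w(Z)$ times a product of a constant number of parameters and their inverses. So all capacities, supplies, and flows have a common denominator of size $\poly(nh/\epsilon)$.

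\section{Applications}\label{sec:Applications}
The weights and capacities of all prefixes of an ordering can be computed in linear time. We can therefore select the best prefix for any of the objectives below within the time bound of Theorem~\ref{Thm:Profile}.

\begin{theorem}\label{Thm:Sparsest}
Given a $K_h$-minor-free graph with polynomially bounded capacities and weights, there is a randomized algorithm with running time $2^{\poly(h/\epsilon)}n^{1+o(1)}$ that with high probability finds a $(1+\epsilon)$-approximate sparsest cut and a $(1+\epsilon)$-approximate minimum quotient cut.
\end{theorem}
\begin{proof}
Let $S$ be optimal for one of the two objectives, with $w(S)\le W/2$. Put $\epsilon'=\epsilon/10$ and let $\eta$ be given by Theorem~\ref{Thm:Light} for $\epsilon'$. Apply Theorem~\ref{Thm:Profile} with accuracy $\epsilon'$ and with accuracy $\epsilon'\eta$, and return the best prefix.

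If $w(S)\le\eta W$, Theorem~\ref{Thm:Light} gives a prefix $T$ with $c_0(\partial T)/w(T)\le(1+\epsilon')c_0(\partial S)/w(S)$ and $W-w(T)\ge(1-\epsilon')W$. If $w(S)>\eta W$, the second application gives a prefix of capacity at most $(1+\epsilon')c_0(\partial S)$ whose two sides weigh at least $1-\epsilon'$ times the corresponding sides of $S$. In both cases, the objective is within a factor $(1+\epsilon')/(1-\epsilon')^2\le1+\epsilon$ of the optimum.
\end{proof}

Taking all weights equal to $1$, or equal to the capacitated degrees, gives the following.

\begin{Cor}
The edge expansion, the conductance, and the minimum normalized cut of a $K_h$-minor-free graph can be approximated within a factor $1+\epsilon$, with high probability, in $2^{\poly(h/\epsilon)}n^{1+o(1)}$ time.
\end{Cor}

Call a cut \emph{$\tau$-balanced} if both sides have weight at least $\tau W$. The next theorem is immediate from Theorem~\ref{Thm:Profile}, and its case $\tau=1/2$ is minimum bisection.

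\begin{theorem}
Let $0<\tau\le1/2$ and let $G$ be a $K_h$-minor-free graph that has a $\tau$-balanced cut. In $2^{\poly(h/\epsilon)}n^{1+o(1)}$ time, one can find with high probability a $(\tau-\epsilon)$-balanced cut whose capacity is at most $1+\epsilon$ times that of a cheapest $\tau$-balanced cut.
\end{theorem}

A graph of genus $g$ is $K_h$-minor-free for some $h=O(\sqrt{g+1})$.

\begin{Cor}
For graphs of genus at most $g$, the results of this section hold with running time $2^{\poly((g+1)/\epsilon)}n^{1+o(1)}$, and no embedding has to be given.
\end{Cor}

\begin{thebibliography}{99}
\small
\bibitem{ACK} A.~Abboud, V.~Cohen-Addad, and P.~N. Klein. New hardness results for planar graph problems in P and an algorithm for sparsest cut. STOC 2020.
\bibitem{AGS} S.~Arora, R.~Ge, and A.~K. Sinop. Towards a better approximation for sparsest cut? FOCS 2013.
\bibitem{ARV} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. J.~ACM 56(2), 2009.
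\bibitem{BNW} A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
\bibitem{BLR} P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. J.~ACM 57(3), 2010.
\bibitem{Deterministic} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
\bibitem{Chambolle} A.~Chambolle. Total variation minimization and a class of binary MRF models. EMMCVPR 2005.
\bibitem{CKLPPS} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
\bibitem{CF} J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. STOC 2025.
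\bibitem{FKM} K.~Fox, P.~N. Klein, and S.~Mozes. A polynomial-time bicriteria approximation scheme for planar bisection. STOC 2015.
\bibitem{GS} V.~Guruswami and A.~K. Sinop. Approximating non-uniform sparsest cut via generalized spectra. SODA 2013.
\bibitem{Hochbaum} D.~S. Hochbaum. An efficient algorithm for image segmentation, Markov random fields and related problems. J.~ACM 48(4), 2001.
\bibitem{KRV} R.~Khandekar, S.~Rao, and U.~Vazirani. Graph partitioning using single commodity flows. J.~ACM 56(4), 2009.
\bibitem{KPR} P.~N. Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. STOC 1993.
\bibitem{KS} B.~Kolbe and J.~Spalding-Jamieson. On eigenvalue bounds for bounded genus graphs and minor-free graphs. arXiv:2608.27179, 2026.
\bibitem{KL} T.~Korhonen and D.~Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results. SODA 2024.
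\bibitem{Kostochka} A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. Combinatorica 4, 1984.
\bibitem{LR} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J.~ACM 46(6), 1999.
\bibitem{Louis} A.~Louis. Cut-matching games on directed graphs. arXiv:1010.1047, 2010.
\bibitem{NearLinearFlow} Maximum flow and minimum-cost flow in near-linear time. Preprint, arXiv:2612.21496, 2026.
\bibitem{PP} J.~K. Park and C.~A. Phillips. Finding minimum-quotient cuts in planar graphs. STOC 1993.
\bibitem{Patel} V.~Patel. Determining edge expansion and other connectivity measures of graphs of bounded genus. SIAM J.~Comput. 42(3), 2013.
\bibitem{Rao} S.~Rao. Faster algorithms for finding small edge cuts in planar graphs. STOC 1992.
\bibitem{Sherman} J.~Sherman. Breaking the multicommodity flow barrier for $O(\sqrt{\log n})$-approximations to sparsest cut. FOCS 2009.
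\bibitem{Thomason} A.~Thomason. An extremal function for contractions of graphs. Math. Proc. Cambridge Philos. Soc. 95, 1984.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{Lem:Dual}}\label{sec:ProofDual}
Add a vertex $o$ with $x_o=0$. Replace the constraint at each terminal $v\in X_i$ by a penalty $M|x_v-x_o-i|$, where $M>2c(E)+\Lambda W$. Since $M$ exceeds the Lipschitz constant of the rest of the objective in each coordinate, every minimizer satisfies the constraints.

Write $(z)_+=\max\{z,0\}$. Each of the functions $\psi(z)$, $q(z)$, and $|z-i|$ is a constant plus a non-negative combination of functions of the form $(z-d)_+$ and $(-z-d)_+$. So, up to a constant, the objective is
\[
 \sum_{e=(u,v)}m_e\,(x_u-x_v-d_e)_+\ =\ \max_{0\le g\le m}\ \sum_{e=(u,v)}g_e\,(x_u-x_v-d_e),
\]
where $e$ ranges over $O(|E|+n/\delta)$ arcs on $V\cup\{o\}$. For fixed $g$, the sum on the right is bounded below in $x$ exactly when $g$ is a circulation. Our problem is therefore the linear programming dual of minimum-cost circulation with capacities $m_e$ and costs $d_e$. One flow computation gives an optimal $g$ and a minimizer $x$. Truncating $x$ to $[0,1]$ does not increase the objective, so we may assume that $x\in[0,1]^V$.

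By complementary slackness, $g_e$ is a subgradient of $z\mapsto m_e(z-d_e)_+$ at $x_u-x_v$. Let $f(u,v)$ be the net flow of $g$ from $u$ to $v$. Summing over the arcs between $u$ and $v$ gives the first condition. In the same way, the net flow from a non-terminal $v$ to $o$ equals $-w(v)p_v$ for a subgradient $-p_v$ of $q$ at $x_v$. Flow conservation at $v$ gives the second condition.\qed

\section{Proof of Lemma~\ref{Lem:Meet}}\label{sec:ProofMeet}
Let $J$ be obtained from $K_h$ by subdividing every edge twice, so that the edge $ij$ becomes a path $i,\,z_{ij},\,z_{ji},\,j$. Then $J$ has at most $3h^2/2$ edges. Orient them arbitrarily, and map the vertices of $J$ to independent samples from $\pi$.

Consider an edge of $J$ whose ends are mapped to $u$ and $v$. With probability
\[
 \min\Bigl\{1,\ \frac{\Pr[P\text{ goes from }u\text{ to }v]}{\pi(u)\pi(v)}\Bigr\},
\]
assign to it a sample of $P$ conditioned on going from $u$ to $v$. Otherwise, assign the empty path. Use independent randomness for different edges. Each assigned path is empty with probability at most $1/(3h^2)$, so with probability at least $1/2$ none is empty.

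Suppose that none is empty and that every two edges of $J$ with no common end have disjoint paths. Let $B_i$ be the union of the paths of the edges at $i$. The subgraphs $B_i$ are connected and pairwise disjoint. The path of the edge $z_{ij}z_{ji}$ joins $B_i$ to $B_j$. It avoids every other $B_l$ and the paths of all other edges of this form. A minimal subpath of it from $B_i$ to $B_j$ can therefore be contracted to an edge. Doing this for all pairs gives a $K_h$-minor, which is impossible.

So with probability at least $1/2$, two edges of $J$ with no common end have paths that meet. There are at most $9h^4/8$ such pairs, so one of them does with probability at least $4/(9h^4)$. The paths of this pair are independent, and each takes any given non-empty value with probability at most that of $P$. The lemma follows.\qed

\section{Proof of Lemma~\ref{Lem:Mix}}\label{sec:ProofMix}
We use the inner product and norm of $L^2(\pi)$. For $v\in I$, define the vector $z_j(v)$ by
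\[
 z_j(v)(u)=\frac{\Pr[V_0=u\mid V_j=v]}{\pi(u)}-1,\qquad\text{and put}\qquad\Psi_j=\sum_v\pi(v)\,\|z_j(v)\|^2.
\]
Then $\Psi_0<k$. By Cauchy--Schwarz, $(V_0,V_j)$ is within total variation distance $\sqrt{\Psi_j}/2$ of $\pi\times\pi$. It thus suffices to reach $\Psi_\ell\le1/(9h^4)$.

Let $Q$ be the distribution of $(V_j,V_{j+1})$ given that the step does not take the option of staying. Both marginals of $Q$ are $\pi$, and $z_{j+1}(v)$ is the mean of $(z_j(u)+z_j(v))/2$ over $(u,v)\sim Q$ conditioned on $v$. Convexity and the parallelogram law give
\begin{equation}\label{eq:Drop}
 \Psi_{j+1}\ \le\ \Psi_j-\tfrac14\,\E_{(u,v)\sim Q}\|z_j(u)-z_j(v)\|^2.
\end{equation}

The vector $g$ drawn in this round is a standard Gaussian in $L^2(\pi)$, and $y(v)=\langle z_j(v),g\rangle$. Call the round \emph{good} if
\[
 \sum_v\pi(v)\,y(v)^2\ge\Psi_j/2\qquad\text{and}\qquad(y(u)-y(v))^2\le C_1\log(2k)\,\|z_j(u)-z_j(v)\|^2\ \text{ for all }u,v.
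\]
The sum on the left has mean $\Psi_j$ and second moment at most $3\Psi_j^2$. So the first condition holds with probability at least $1/12$, by the Paley--Zygmund inequality. For a large constant $C_1$, the second fails with probability at most $1/60$, by the Gaussian tail bound and a union bound. Conditioned on the past, a round is thus good with probability at least $1/15$.

Under $Q$, the values $y(u)$ and $y(v)$ lie weakly on opposite sides of the median $y^*$. Since $\sum_v\pi(v)y(v)=0$,
\[
 \E_{(u,v)\sim Q}\,(y(u)-y(v))^2\ \ge\ \sum_u\pi(u)\,(y(u)-y^*)^2\ \ge\ \sum_u\pi(u)\,y(u)^2.
\]
By~\eqref{eq:Drop}, no round increases $\Psi$, and a good round that is not aborted multiplies it by at most $1-1/(8C_1\log(2k))$. If the constant $C$ in the definition of $\ell$ is large enough, then $\ell/30$ good rounds bring $\Psi$ below $1/(9h^4)$. By the Chernoff bound, the probability that a run completes $\ell$ rounds of which fewer than $\ell/30$ are good is at most $e^{-\ell/120}$.\qed

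\end{document}
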